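\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Hardy's problem in the Selberg class]{Euler products with prescribed horizontal distribution of zeros and Hardy's problem in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The question whether a non-constant function of the Selberg class must vanish on the critical line is answered in the negative. For all $d\ge 9$ and $\delta>1/d$, this class contains a function of degree $d$ with no zero in the strip $\delta\le\Re s\le1-\delta$, and the constant $1/d$ is optimal. Moreover, the limit distributions of the real parts of the zeros are exactly the probability measures symmetric about $1/2$ with compact support in $(0,1)$. The proof has three ingredients. First, completely multiplicative sequences with prescribed moments on short intervals are built. Second, we construct zero-free solutions of the functional equation with prescribed size. Finally, a fixed point argument produces an Euler product whose zeros are governed by one of these solutions.
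\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the horizontal location of the zeros of $L$-functions, and the extent to which it is dictated by the Euler product and the functional equation. The usual framework for this question is the class $\cS$ introduced by Selberg \cite{Selberg} (see also \cite{Steuding}). Writing $s=\sigma+it$, it consists of the series $F(s)=\sum_{n\ge1}a_nn^{-s}$ such that:
\begin{enumerate}
\item[(S$_1$)] $a_n\ll_\eta n^\eta$ for every $\eta>0$;
\item[(S$_2$)] $(s-1)^mF(s)$ is entire of finite order for some integer $m\ge0$;
\item[(S$_3$)] some function $\Lambda(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)F(s)$, with $Q,\lambda_j>0$ and $\Re\mu_j\ge0$, satisfies $\Lambda(s)=e^{i\theta}\,\overline{\Lambda(1-\bar s)}$ for a real constant $\theta$;
\item[(S$_4$)] for $\sigma>1$, $\log F(s)$ is a Dirichlet series supported on the prime powers, whose coefficients are $O(n^{\vartheta})$ for some $\vartheta<1/2$.
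\end{enumerate}
The number $d=2\sum_j\lambda_j$ is the \emph{degree} of $F$, and $\cS_d$ is the set of the elements of $\cS$ of degree $d$.

Two theorems of 1914 tie the zeros of $\zeta$ to the critical line $\sigma=1/2$. Hardy \cite{Hardy} proved that infinitely many of them lie on this line. Bohr and Landau \cite{BL} proved that all but a vanishing proportion lie arbitrarily close to it. Both statements are far weaker than the Riemann hypothesis, which Selberg conjectured for the whole class $\cS$. However, they have been derived from the axioms only in small degree.

When $0<d<2$, the class reduces to $\zeta$ and the shifted Dirichlet $L$-functions, by the work of Kaczorowski and Perelli \cite{KP1,KP7}, and both theorems hold. Mukhopadhyay, Srinivas and Rajkumar \cite{MSR} ask whether Hardy's theorem extends to $\cS$, and they prove it in degree $2$ under additional conditions; see \cite{HMV} for recent work in degrees $1$ and $2$. The Bohr--Landau theorem is known for $d\le2$. For larger $d$, the mean value method only confines almost all zeros to the strip $1/d\le\sigma\le1-1/d$ (Proposition~\ref{potter} below). Clustering near the critical line is therefore taken as a hypothesis by Bombieri and Friedlander \cite{BF}, and more recently by Smith \cite{Smith}. The two questions read as follows.

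\begin{problem}\label{pb}
Let $F\in\cS$ be non-constant.
\begin{enumerate}
\item Does $F$ have infinitely many zeros on the critical line?
\item Given $\eta>0$, is the number of zeros $\beta+i\gamma$ of $F$ with $\beta>1/2+\eta$ and $0<\gamma\le T$ equal to $o(T\log T)$?
\end{enumerate}
\end{problem}

Much flexibility appears as soon as some axioms are dropped. If $\chi$ is an odd primitive character, $L(2s,\chi)L(2s-1,\chi)$ satisfies (S$_2$) and (S$_3$) and has no zero on the critical line, but its coefficients are too large. Without Euler product, a functional equation may have an infinite dimensional space of solutions, as Hecke found \cite{Hecke}. Without functional equation, the zeros of an Euler product can be prescribed in large regions, as shown by Seip \cite{Seip} and by Bochkov and Romanov \cite{BR}. From these last works we borrow the idea of imitating a continuous density by coefficients carried by the primes of short intervals. We also use the classical interpretation of a functional equation in terms of a Hankel transform \cite{Bochner}.

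Here the real parts of the zeros are prescribed while all four axioms are kept. Three ingredients are combined.

The first one is a multiplicative quadrature rule. With every small density $f$ on $(0,\infty)$ is associated a completely multiplicative sequence $(a_n)$, such that $\sum a_n\delta_n$ and $f(x)\,dx$ have the same first forty moments on each interval of a partition into short intervals. The difference of their Mellin transforms, called the \emph{defect}, continues analytically across the critical strip and is rarely large.

The second one is a family of holomorphic solutions $G$ of the functional equation, which have no zero in the critical strip and whose size is described by a given weight. They are not Dirichlet series, but Mellin transforms of small oscillating densities.

The third one is a fixed point argument. It provides $f$ such that $\sum a_nn^{-s}$ is the sum of $G$ and of the symmetrized defect. The weight depends on $f$: it is raised at the rare heights where the defect is large, so that no zero can enter the central strip.

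This leads to the following answer.

\begin{theorem}\label{answer}
Both parts of Problem~\ref{pb} have a negative answer. There is a non-constant $F\in\cS$ with no zero in the strip $1/8\le\sigma\le7/8$.
\end{theorem}

The next section gives the optimal form of this statement, and describes all the limit distributions which can replace the Bohr--Landau theorem.

\section{Statements of the main results}\label{statements}

\subsection{Notations, and the known restriction}

Zeros are written $\rho=\beta+i\gamma$ and are counted with multiplicity. For $F\in\cS_d$ with $d>0$, let $N_F(T)$ be the number of zeros with $0\le\beta\le1$ and $0<\gamma\le T$, and let $N_F(\sigma,T)$ count those with $\beta>\sigma$. The Riemann--von Mangoldt formula \cite{Selberg,Steuding} states that, for some constant $c_F$,
\begin{equation}\label{rvm}
N_F(T)=\frac d{2\pi}T\log T+c_FT+O(\log T).
\end{equation}

\begin{definition}
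A probability measure $\nu$ on $[0,1]$ is the \emph{horizontal distribution} of $F$ when
$$
\frac1{N_F(T)}\sum_{0\le\beta\le1,\ 0<\gamma\le T}\delta_\beta\longrightarrow\nu\quad\text{weakly as }T\to\infty.
$$
A measure is \emph{symmetric} when it is invariant under $\beta\mapsto1-\beta$.
\end{definition}

By (S$_3$), a horizontal distribution is symmetric. Its support is restricted by the next result, which follows from Potter's mean value theorem (\cite{Potter}, \cite[Ch.~6]{Steuding}) and Littlewood's lemma \cite[\S9.15]{Titchmarsh}.

\begin{proposition}\label{potter}
Let $F\in\cS_d$ with $d>0$. For every $\sigma>\max(1/2,1-1/d)$, one has $\int_1^T|F(\sigma+it)|^2dt\ll T$ and $N_F(\sigma,T)\ll T$.
\end{proposition}

\subsection{Euler products with prescribed zeros}

All our results are deduced from the following construction.

\begin{theorem}\label{main}
Let $d\ge9$ and $\ep\in(0,1)$ be real numbers, and let
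$$
\tfrac12\le b_-\le b_+\le1-\tfrac1d,\qquad b_+-b_-\le\tfrac19 .
$$
Let $\nu$ be a symmetric probability measure carried by $[1-b_+,1-b_-]\cup[b_-,b_+]$. For every large enough real number $q$, there is a completely multiplicative sequence $(a_n)$ with values in $[-1,1]$ such that $F(s)=\sum a_nn^{-s}$ has the following properties.
\begin{enumerate}
\item $F$ is entire of finite order, and $q^{s/2}\,\Gamma\big(\frac d2(s+\frac72)\big)F(s)$ is invariant under $s\mapsto1-s$. In particular $F\in\cS_d$.
\item $F(s)\ne0$ whenever $1-b_-+\ep\le\sigma\le b_--\ep$.
\item The horizontal distribution of $F$ is $\nu$.
\end{enumerate}
\end{theorem}

\begin{remark}
These functions satisfy $|a_p|\le(\log p)^{-2}$ for every prime $p$, so they are not automorphic. Our results concern the axioms (S$_1$)--(S$_4$), and say nothing about the zeros of automorphic $L$-functions. No hypothesis on the zeros of $\zeta$ is used.
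\end{remark}

\subsection{The widest zero-free strips. Proof of Theorem~\ref{answer}}

\begin{theorem}\label{strip}
Let $d\ge9$ and $\delta\in(0,1/2]$.
\begin{enumerate}
\item If $\delta>1/d$, some entire $F\in\cS_d$ has no zero in the strip $\delta\le\sigma\le1-\delta$.
\item If $\delta<1/d$, every $F\in\cS_d$ has infinitely many zeros in this strip.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Theorem~\ref{main} with $b_-=b_+=1-1/d$ and $\ep=\delta-1/d$. Item (2) follows from \eqref{rvm}, Proposition~\ref{potter} and the symmetry of the zeros.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{answer}]
Take $d=9$ and $\delta=1/8$ in Theorem~\ref{strip}(1). Then $F$ has no zero on the critical line, and by symmetry $N_F(7/8,T)\sim N_F(T)/2$.
\end{proof}

\begin{remark}
The function used for Theorem~\ref{strip}(1) has horizontal distribution $\frac12(\delta_{1/d}+\delta_{1-1/d})$. Hence the abscissa $1-1/d$ is optimal in both parts of Proposition~\ref{potter}, for every $d\ge9$.
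\end{remark}

\subsection{Characterization of the horizontal distributions}

\begin{theorem}\label{charac}
A probability measure $\nu$ is the horizontal distribution of a non-constant element of $\cS$ if and only if it is symmetric and its support is a compact subset of $(0,1)$.

In this case, $\nu$ is the horizontal distribution of an entire $F\in\cS_d$ for every large enough real $d$. If $1/2\notin\operatorname{supp}\nu$, then $F$ can be chosen without zeros on the critical line.
\end{theorem}

\begin{proof}
Necessity follows from (S$_3$) and Proposition~\ref{potter}. Conversely, let $K$ be the convex hull of $\operatorname{supp}\nu\cap[1/2,1)$. Partition $K$ into at most five intervals of length at most $1/10$, and split $\nu$ according to the interval which contains $\max(\beta,1-\beta)$. This gives $\nu=\sum_im_i\nu_i$, where $m_i>0$ and the $\nu_i$ are symmetric probability measures.

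Let $d$ be so large that $m_id\ge9$ and $1-1/(m_id)\ge\max K$ for all $i$. Theorem~\ref{main} provides $F_i\in\cS_{m_id}$ with horizontal distribution $\nu_i$. If $\min K>1/2$ and $\ep$ is small, $F_i$ has no zero on the critical line. By \eqref{rvm}, $F=\prod_iF_i\in\cS_d$ has the required properties.
\end{proof}

The constants $9$ and $1/9$ have not been optimized. Nothing is claimed for the degrees $2\le d<9$, nor for the value $\delta=1/d$ in Theorem~\ref{strip}.

\subsection{Conventions and plan of the proof}

The remaining sections prove Theorem~\ref{main}. The data $d,\ep,b_\pm,\nu$ are fixed, and we set
\begin{equation}\label{param}
c=1-\tfrac1d-b_+\in\big[0,\tfrac12-\tfrac1d\big],\qquad
\omega=\tfrac92(1-c-b_-)=\tfrac92\big(b_+-b_-+\tfrac1d\big)\in(0,1].
\end{equation}
We write $\tau=\tau(t)=|t|+2$ and $x_+=\max(x,0)$, and $p$ always denotes a prime. Implied constants may depend on $d,\ep,b_\pm$. Until Section~\ref{secdist}, \emph{they depend neither on $q\ge3$ nor on the density $f$} introduced below.

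Section~\ref{secquad} contains the quadrature rule and the estimates on its defect. Section~\ref{secfe} provides two ways of producing solutions of the functional equation. The function $F$ is built in Section~\ref{secfix}, and its zeros are located in Section~\ref{seczeros}.

\section{Multiplicative sequences with prescribed local moments}\label{secquad}

Given a large number $x_1$, set
$$
x_{j+1}=x_j+160\,x_j^{21/40},\qquad I_0=(0,x_1),\qquad I_j=[x_j,x_{j+1})\subset[x_j,2x_j]\quad(j\ge1).
$$
Section~\ref{sectwo} shows that the primes of $I_j$ can reproduce any forty moments, and that the composite numbers are a small perturbation. The sequence $(a_n)$ is defined in Section~\ref{secseq}, and the defect is studied in Section~\ref{secdefect}.

\subsection{Primes and composite numbers in the intervals $I_j$}\label{sectwo}

Two facts on primes are used. The first one is the lower bound of Baker, Harman and Pintz \cite{BHP}: for all large $y$,
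\begin{equation}\label{bhp}
\pi(y+y^{21/40})-\pi(y)\gg y^{21/40}/\log y .
\end{equation}
The second one is the Brun--Titchmarsh inequality \cite{MV1}: an interval of length $h\ge2$ contains $O(h/\log h)$ primes.

\begin{lemma}\label{interp}
There is an absolute constant $C_1\ge1$ such that the following holds when $x_1$ is large. For every $j\ge1$, there are real polynomials $(\ell_p)_{p\in I_j}$ such that
$$
\sup_{I_j}|\ell_p|\le C_1\frac{\log x_j}{|I_j|},
$$
and $P=\sum_{p\in I_j}P(p)\ell_p$ for every polynomial $P$ of degree less than $40$.
\end{lemma}

\begin{proof}
Cut $I_j$ into $80$ intervals of length $2x_j^{21/40}$, and keep every other one. By \eqref{bhp}, there is an integer $m\gg|I_j|/\log x_j$ such that each of them contains at least $m$ primes. Form $m$ disjoint sets of $40$ primes, each set having one element in each kept interval.

The points of such a set are $|I_j|/80$-separated, so its Lagrange polynomials are bounded by $80^{39}$ on $I_j$. Let $\ell_p$ be $1/m$ times the Lagrange polynomial of $p$ relative to its set, and let $\ell_p=0$ if $p$ is not used. Averaging the $m$ interpolation formulas gives the result.
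\end{proof}

Let $w$ be the completely multiplicative function such that $w(p)=(\log p)^{-2}$ for $p\ge x_1$, and $w(p)=0$ for $p<x_1$.

\begin{lemma}\label{comp}
There is an absolute constant $C_2$ such that, for $x_1$ large and $j\ge1$,
$$
\sum_{n\in I_j,\ n\text{ composite}}w(n)\le\frac{C_2}{\log x_1}\cdot\frac{|I_j|}{(\log x_j)^3}.
$$
\end{lemma}

\begin{proof}
Write $x=x_j$, and let $p$ be the largest prime factor of $n$.

\smallskip\noindent\textbf{Case 1: $p>x^{3/4}$.} Then $n=mp$ with $1<m\le2x^{1/4}$. For a given $m$, the prime $p$ lies in an interval of length $|I_j|/m\ge x^{1/4}$. By the Brun--Titchmarsh inequality, these integers contribute
$$
\ll\frac{|I_j|}{(\log x)^3}\sum_{m>1}\frac{w(m)}m
=\frac{|I_j|}{(\log x)^3}\Big(\prod_{p\ge x_1}\Big(1-\frac1{p\log^2p}\Big)^{-1}-1\Big)
\ll\frac{|I_j|}{(\log x)^3(\log x_1)^2}.
$$

\smallskip\noindent\textbf{Case 2: $p\le x^{3/4}$.} Then $n=m_1m_2$ with $m_1,m_2\ge x^{1/4}$. Indeed, take $m_1=p$ if $p\ge x^{1/4}$, and otherwise multiply prime factors of $n$ until the product reaches $x^{1/4}$. Since a product of numbers larger than $2$ is at least their sum, one has $w(m)\le(\log m)^{-2}$ for all $m>1$. Hence $w(n)\ll(\log x)^{-4}$, and these integers contribute $O(|I_j|(\log x)^{-4})$.
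\end{proof}

\subsection{The sequence associated with a density}\label{secseq}

Set $c_0=1/(8C_1)$, and fix $x_1$ once and for all so that the two lemmas hold and $C_2/\log x_1\le c_0$.

\begin{definition}
For $x>0$, let
$$
E(x)=c_0\,\frac{\min(x^2,x^{-c})}{\log^3(x+2)}.
$$
The set $\cB$ consists of the real functions $f\in L^\infty(0,\infty)$ such that $|f|\le E$ almost everywhere. It is endowed with the weak-$*$ topology.
\end{definition}

The set $\cB$ is convex, compact and metrizable.

\begin{proposition}\label{quad}
With every $f\in\cB$ one can associate a real completely multiplicative sequence $(a_n)$ such that:
\begin{enumerate}
\item $|a_n|\le w(n)n^{-c}$ for all $n$;
\item the measures
$$
\alpha_j=\sum_{n\in I_j}a_n\delta_n-\one_{I_j}(x)f(x)\,dx\qquad(j\ge0)
$$
annihilate, for $j\ge1$, the polynomials of degree less than $40$;
\item each $a_n$ is a continuous function of $f$.
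\end{enumerate}
\end{proposition}

\begin{proof}
Set $a_p=0$ for $p<x_1$. Let $j\ge1$, and suppose that $a_p$ is defined and satisfies (1) and (3) for all $p<x_j$. The prime factors of a composite $n\in I_j$ are smaller than $x_j$, so $a_n$ is already defined. For $p\in I_j$, set
$$
a_p=\int_{I_j}\ell_p(x)f(x)\,dx-\sum_{n\in I_j,\ n\text{ composite}}a_n\ell_p(n).
$$
Then (3) is clear, and (2) follows from Lemma~\ref{interp}. Finally, Lemmas~\ref{interp} and~\ref{comp} yield
$$
|a_p|\le2c_0C_1\,x_j^{-c}(\log x_j)^{-2}=\tfrac14x_j^{-c}(\log x_j)^{-2}\le p^{-c}(\log p)^{-2}.\qedhere
$$
\end{proof}

The vanishing moments are used in the following form. Let $j\ge1$, and let $\varphi$ be a smooth function such that $|\varphi|\le A$ and $|x^{40}\varphi^{(40)}(x)|\le AV^{40}$ on $I_j$. Then
\begin{equation}\label{taylor}
\Big|\int\varphi\,d\alpha_j\Big|\ll A\,|I_j|\,x_j^{-c}\big(Vx_j^{-19/40}\big)^\theta\qquad\text{for all }\theta\in[0,40].
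\end{equation}
Indeed, the total variation of $\alpha_j$ is $O(|I_j|x_j^{-c})$, which gives the case $\theta=0$. Subtracting from $\varphi$ its Taylor polynomial of degree $39$ gives the case $\theta=40$. The other cases are geometric means of these two.

\subsection{The defect and its large values}\label{secdefect}

\begin{definition}
The \emph{defect} of $f\in\cB$ is $B(s)=\sum_{j\ge0}\int x^{-s}\,d\alpha_j(x)$.
\end{definition}

The term $j=0$ equals $1-\int_0^{x_1}f(x)x^{-s}dx$, and it is holomorphic for $\sigma<3$. By \eqref{taylor},
\begin{equation}\label{tail}
\int x^{-s}\,d\alpha_j(x)\ll\tau^{40}\,|I_j|\,x_j^{-\sigma-19}\qquad(j\ge1,\ -2\le\sigma\le3).
\end{equation}
Hence $B$ is holomorphic for $-2<\sigma<3$, and $B(s)=O(\tau^{40})$ on each closed substrip. Moreover $B(\bar s)=\overline{B(s)}$, and
\begin{equation}\label{BF}
B(s)=\sum_{n\ge1}a_nn^{-s}-\int_0^\infty f(x)x^{-s}dx\qquad(1<\sigma<3).
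\end{equation}
The size of $B$ near the height $t$ is measured by
\begin{equation}\label{defM}
M(t)=\max\Big\{\tau(t)^{-\frac94(b_--\sigma)_+}\,|B(\sigma+iv)|:\ 0\le\sigma\le1,\ |v-t|\le1\Big\}.
\end{equation}
This function is even, continuous, and $O(\tau^{40})$.

\begin{proposition}\label{large}
For all $\eta\in(0,1)$ and $T\ge2$,
$$
\int_{T\le\tau\le2T}\big(M(t)-\tau^\eta\big)_+\,dt\ll_\eta T^{\omega-\eta/2}.
$$
\end{proposition}

\begin{proof}
One may assume that $T$ is large in terms of $\eta$. Set $L=T^{9/4}$, and let $T\le\tau(t)\le2T$.

\smallskip\noindent\textbf{Step 1: Dyadic decomposition.} By \eqref{tail}, on the rectangle appearing in \eqref{defM}, the terms of $B$ with $x_j\ge L$ contribute $O(T^{40}L^{-18})=O(1)$. The range $0<x\le1$ also contributes $O(1)$. What remains is a sum of $O(\log T)$ entire functions $P$. Each of them is either the sum $\sum a_nn^{-s}$ or the integral $-\int f(x)x^{-s}dx$ over a subinterval of some $(N,2N]$, with $1\le N\le2L$.

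Let $P^*(t)$ be the maximum of $|N^{s-b_-}P(s)|$ on the same rectangle. Since $L^{-(b_--\sigma)_+}\le2N^{\sigma-b_-}$ for $0\le\sigma\le1$, one has
\begin{equation}\label{MP}
M(t)\le C\Big(1+\sum_PP^*(t)\Big),\qquad P^*(t)\ll N.
\end{equation}

\smallskip\noindent\textbf{Step 2: Moments.} Suppose that $N>T^{\eta/2}$. If $P$ is an integral, set $m=1$. If $P$ is a sum, let $m$ be the least positive integer such that $N^m\ge T$. In both cases $m\le1+2/\eta$ and $N^m\le2L$, because $N^m<T^2$ when $m\ge2$. We claim that, for $-1\le\sigma\le2$,
$$
\int_{-2T}^{2T}|P(\sigma+iv)|^{2m}dv\ll_\eta T^{\eta/8}N^{2m(1-c-\sigma)}.
$$
For an integral, this is Plancherel's theorem. For a sum, one has $P^m=\sum_{n\asymp N^m}h_nn^{-s}$ with $h_n\ll_\eta T^{\eta/16}n^{-c}$, by the divisor bound. The mean value theorem for Dirichlet polynomials \cite{MV2} then bounds the left-hand side by $O\big(\sum(T+n)|h_n|^2n^{-2\sigma}\big)$, and the claim follows since $T\le N^m$.

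The function $|N^{s-b_-}P(s)|^{2m}$ is subharmonic, so it is bounded by its averages over discs of radius $1$. By the claim and \eqref{param},
\begin{equation}\label{moment}
\int_{\tau\le2T}P^*(t)^{2m}dt\ll_\eta T^{\eta/8}N^{2m(1-c-b_-)}\ll T^{\omega+\eta/8}.
\end{equation}

\smallskip\noindent\textbf{Step 3: Conclusion.} In \eqref{MP}, the constant term and the terms with $P^*(t)\le T^{3\eta/4}$ contribute at most $T^\eta$ in total. They include all those with $N\le T^{\eta/2}$. Each of the other terms satisfies $P^*(t)\le T^{-3\eta/4}P^*(t)^{2m}$. By \eqref{moment}, the integral in the statement is $O_\eta(T^{\omega-5\eta/8}\log T)$.
\end{proof}

\section{Solutions of the functional equation}\label{secfe}

The functional equation of Theorem~\ref{main} reads $F(s)=X(s)F(1-s)$, where
$$
X(s)=q^{1/2-s}\,\frac{\Gamma\big(\frac d2(\frac92-s)\big)}{\Gamma\big(\frac d2(s+\frac72)\big)}.
$$
The function $X$ is holomorphic for $\sigma<9/2$, has no zero when $-7/2<\sigma<9/2$, and satisfies $X(s)X(1-s)=1$. Let $Y$ be its square root in this strip which is positive on the real axis, so that $Y(s)Y(1-s)=1$. Set
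$$
D(t)=(q\tau^d)^{1/2},\qquad D_T=(qT^d)^{1/2}.
$$
Stirling's formula gives
\begin{equation}\label{sizeY}
|Y(s)|\asymp D(t)^{1/2-\sigma}\qquad(-2\le\sigma\le3).
\end{equation}

A first solution of the functional equation is $B(s)+X(s)B(1-s)$. Section~\ref{sechankel} shows that its second term is the Mellin transform of a density much smaller than $E$. In Section~\ref{secG}, zero-free solutions are built, which are also Mellin transforms of such densities.

\subsection{The Hankel transform of the defect}\label{sechankel}

Let $J_{4d-1}$ be the Bessel function of order $4d-1$, and set
$$
k(u)=\tfrac2d\,u^{-1/2}\,r\,J_{4d-1}(2r),\qquad\text{where } r=(u/q)^{1/d}.
$$
The expansions of Bessel functions at $0$ and at infinity give
\begin{equation}\label{kernel}
u^nk^{(n)}(u)\ll u^{-1/2}\min(r^{4d},r^{1/2})\,(1+r)^n\qquad(0\le n\le40).
\end{equation}
Weber's integral \cite[\S13.24]{Watson} states that
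$$
2\int_0^\infty r^zJ_\mu(2r)\,dr=\Gamma\Big(\frac{\mu+1+z}2\Big)\Big/\,\Gamma\Big(\frac{\mu+1-z}2\Big)\qquad(-\mu-1<\Re z<-\tfrac12).
$$
With $z=d(1/2-s)$, this becomes the absolutely convergent formula
\begin{equation}\label{weber}
\int_0^\infty k(u)u^{-s}du=X(s)\qquad(1<\sigma<3).
\end{equation}

For $f\in\cB$ and $y>0$, define
$$
\cH_jf(y)=\int k(xy)\,d\alpha_j(x),\qquad \cH f=\sum_{j\ge0}\cH_jf.
$$

\begin{proposition}\label{hankel}
There are functions $H_j$, independent of $f$, such that $|\cH_jf|\le H_j$ and $\sum_jH_j\ll q^{-1/(2d)}E$. Moreover,
$$
\int_0^\infty\cH f(y)\,y^{-s}dy=X(s)B(1-s)\qquad(1<\sigma<3).
$$
\end{proposition}

\begin{proof}
Set $\kappa=1/2-c\in[1/d,1/2]$. Let $\theta\in[0,40]$, and let $\lambda$ satisfy $1/2+\theta\le d\lambda\le4d$. Then $\min(r^{4d},r^{1/2})(1+r)^\theta\ll r^{d\lambda}$ for all $r>0$. So \eqref{taylor} and \eqref{kernel} give, for $j\ge1$,
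\begin{equation}\label{Hj}
\cH_jf(y)\ll y^{-1/2}(y/q)^\lambda\,|I_j|\,x_j^{-1+\kappa+\lambda-19\theta/40}.
\end{equation}
Also $k(u)\ll u^{-1/2}(u/q)^\lambda$, hence $\cH_0f(y)\ll y^{-1/2}(y/q)^\lambda$.

The bounds \eqref{Hj} are summable in $j$ as soon as $\kappa+\lambda<19\theta/40$. Two choices are made.
\begin{itemize}
\item The pair $(\theta,\lambda)=(8,3)$ is suitable, since $\kappa+3<19/5$.
\item Take $\theta=80\kappa/19$ and $\lambda=\kappa':=(1/2+\theta)/d$. The condition becomes $\kappa'<\kappa$. It holds because $d\ge9$ implies
$$
d(\kappa-\kappa')=\kappa\Big(d-\frac{80}{19}\Big)-\frac12\ge\frac12-\frac{80}{19d}>0.
$$
\end{itemize}
Let $H_j$ be the smaller of the two resulting bounds. Then
$$
\sum_jH_j(y)\ll q^{-\kappa'}\min\big(y^{5/2},\,y^{-c-(\kappa-\kappa')}\big)\ll q^{-1/(2d)}E(y).
$$

By \eqref{weber} and Fubini's theorem, $\int\cH_jf(y)y^{-s}dy=X(s)\int x^{s-1}d\alpha_j(x)$. These identities can be summed over $j$, since $E(y)y^{-\sigma}$ is integrable when $1<\sigma<3$.
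\end{proof}

\subsection{Zero-free solutions with prescribed size}\label{secG}

Let $\phi(z)=1/\cos(z/10)$. This function is even and real on $\R$, and
\begin{equation}\label{phi}
\Re\phi(z)\asymp|\phi(z)|\asymp e^{-|\Im z|/10}\qquad(|\Re z|\le5/2).
\end{equation}

\begin{definition}
A \emph{weight} is an even measurable function $W:\R\to[0,\infty)$ bounded by a polynomial. With a weight is associated the function
$$
G_W(s)=Y(s)\int_\R\phi\big(s-\tfrac12-iv\big)W(v)\,dv.
$$
\end{definition}

The function $G_W$ is holomorphic near the strip $-2\le\sigma\le3$, and real on the real axis. The integral is invariant under $s\mapsto1-s$, so $G_W(s)=X(s)G_W(1-s)$. By \eqref{sizeY} and \eqref{phi}, one has in this strip
\begin{equation}\label{sizeG}
|G_W(s)|\asymp D(t)^{1/2-\sigma}\int_\R e^{-|t-v|/10}W(v)\,dv.
\end{equation}

For $T\in\{2,4,8,\dots\}$, let $\one_T$ be the indicator function of $\{t:T\le\tau(t)<2T\}$. The function $G_{W\one_T}$ decays exponentially in the strip. Hence
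\begin{equation}\label{defg}
g_T(x)=\frac1{2\pi i}\int_{\Re s=\sigma}G_{W\one_T}(s)\,x^{s-1}ds\qquad(x>0)
\end{equation}
is real and does not depend on $\sigma\in[0,3]$. Below, $\operatorname{Var}$ stands for the total variation on $\R$.

\begin{proposition}\label{selfdual}
Let $W=W_0+W_1$ be a sum of two weights such that, for all $T\in\{2,4,8,\dots\}$,
\begin{equation}\label{admissible}
\operatorname{Var}(W_0\one_T)+T^{-1/2}\|W_1\one_T\|_{L^1}\ll D_T^{\,b_+-1/2}(\log T)^{-3}.
\end{equation}
Then
\begin{equation}\label{gT}
g_T(x)\ll q^{-1/(3d)}E(D_T)\min\big(D_T/x,\,(x/D_T)^2\big).
\end{equation}
Moreover, $g_W=\sum_Tg_T$ satisfies $g_W\ll q^{-1/(3d)}E$, and
$$
\int_0^\infty g_W(x)x^{-s}dx=G_W(s)\qquad(1<\sigma<3).
$$
\end{proposition}

\begin{proof}
Fix $x>0$ and $\sigma\in\{0,3\}$. By Fubini's theorem,
\begin{equation}\label{gK}
g_T(x)=\frac{x^{\sigma-1}}{2\pi}\int_\R K(v)W(v)\one_T(v)\,dv,
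\end{equation}
where
$$
K(v)=\int_\R\phi\big(\sigma-\tfrac12+iu\big)\,Y\big(\sigma+i(v+u)\big)\,x^{i(v+u)}du.
$$

\smallskip\noindent\textbf{Step 1: Bounds for $K$.} We claim that for every interval $J\subset\{T\le\tau<2T\}$,
\begin{equation}\label{K}
\sup_J|K|\ll D_T^{1/2-\sigma},\qquad\Big|\int_JK(v)\,dv\Big|\ll T^{1/2}D_T^{1/2-\sigma}.
\end{equation}
By \eqref{sizeY}, $Y(\sigma+i(v+u))\ll(1+|u|)^{2d}D_T^{1/2-\sigma}$ for $v\in J$. Together with \eqref{phi}, this gives the first bound, and the second one when $T\le8$. It also shows that the range $|u|>T/2$ contributes $O(D_T^{1/2-\sigma})$ to $\int_JK$.

Suppose now that $T\ge16$ and $|u|\le T/2$. On $J+u$ one has $|t|\asymp T$, and Stirling's formula reads
$$
Y(\sigma+it)=C_\pm\,(q|t|^d)^{1/4-\sigma/2}\,e^{-i\psi(t)}\big(1+O(1/T)\big),\qquad\psi''(t)=\frac d{2t}.
$$
Here $\psi$ is real, and $C_\pm$ depends only on $d$, $\sigma$ and the sign of $t$. Van der Corput's second derivative test \cite[Lemma 4.4]{Titchmarsh}, followed by an integration by parts against the monotone amplitude, yields
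$$
\int_{J+u}Y(\sigma+it)\,x^{it}dt\ll T^{1/2}D_T^{1/2-\sigma},
$$
uniformly in $x$. Integrating in $u$ proves \eqref{K}.

\smallskip\noindent\textbf{Step 2: Proof of \eqref{gT}.} In \eqref{gK}, the first bound of \eqref{K} is used for $W_1$, and the second one for $W_0$, after an integration by parts. Since $T^{1/2}=q^{-1/(2d)}D_T^{1/d}$, \eqref{admissible} and \eqref{param} give
$$
g_T(x)\ll\Big(\frac x{D_T}\Big)^{\sigma-1}\frac{T^{1/2}D_T^{\,b_+-1}}{(\log T)^3}
=\Big(\frac x{D_T}\Big)^{\sigma-1}\frac{q^{-1/(2d)}D_T^{-c}}{(\log T)^3}.
$$
As $\log(D_T+2)\ll\log q\,\log T$, the two values of $\sigma$ provide \eqref{gT}.

\smallskip\noindent\textbf{Step 3: Summation.} The numbers $D_T\ge1$ form a geometric progression. When $x\le1$, \eqref{gT} gives $\sum_T|g_T(x)|\ll q^{-1/(3d)}x^2$. When $x\ge1$, one has $E(D_T)\ll E(x)\max\big(1,(x/D_T)^{3/4}\big)$, because $c\le1/2$. In both cases $\sum_T|g_T(x)|\ll q^{-1/(3d)}E(x)$.

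By Mellin inversion, $\int g_T(x)x^{-s}dx=G_{W\one_T}(s)$ for $1<\sigma<3$. The last assertion follows by dominated convergence.
\end{proof}

\section{Construction of the function $F$}\label{secfix}

\subsection{A weight adapted to $\nu$ and to the defect}

Let $b_0:[0,1)\to[b_-,b_+]$ be a non-decreasing function whose law under Lebesgue measure is the image of $\nu$ by $\beta\mapsto\max(\beta,1-\beta)$. Denoting by $\{\cdot\}$ the fractional part, set
$$
b(t)=b_0\big(\{\log^2\tau\}\big).
$$
At a typical height $t$, the zeros of $F$ will lie near the abscissae $b(t)$ and $1-b(t)$.

\begin{definition}\label{defW}
The weight associated with $f\in\cB$ is $W=W_0+W_1$, where
$$
W_0(t)=\frac{D(t)^{\,b(t)-1/2}}{(\log\tau)^4},\qquad W_1(t)=D(t)^{\,b_--1/2}\big(M(t)-\tau^\ep\big)_+ .
$$
\end{definition}

Only $W_1$ depends on $f$. Its role is to make $G_W$ dominate the defect at every height.

\begin{lemma}\label{Wok}
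The weight $W$ satisfies \eqref{admissible}, uniformly in $f$ and $q$. Moreover,
\begin{equation}\label{Wlow}
W(t)\gg D(t)^{\,b_--1/2}\,\tau^{-2\ep}M(t)\qquad(t\in\R).
\end{equation}
\end{lemma}

\begin{proof}
The set $\{T\le\tau<2T\}$ is a union of $O(\log T)$ intervals, on each of which $D(t)^{b(t)-1/2}$ and $\log\tau$ are monotone. On this set $W_0\ll D_T^{\,b_+-1/2}(\log T)^{-4}$. This gives the required bound for $\operatorname{Var}(W_0\one_T)$.

By Proposition~\ref{large},
\begin{equation}\label{W1}
\|W_1\one_T\|_{L^1}\ll D_T^{\,b_--1/2}\,T^{\omega-\ep/2}.
\end{equation}
Since $d\ge9$, one has $T^{9/2}\le D_T$, and \eqref{param} yields $T^\omega\le T^{1/2}D_T^{\,b_+-b_-}$. This proves \eqref{admissible}.

For \eqref{Wlow}, use $W_0\gg D^{\,b_--1/2}\tau^{-\ep}$ when $M\le2\tau^\ep$, and $W_1\ge D^{\,b_--1/2}M/2$ otherwise.
\end{proof}

\subsection{The fixed point. Proof of Theorem~\ref{main}(1)}

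\begin{proposition}\label{fixed}
If $q$ is large enough, there is $f\in\cB$ such that $f=g_W+\cH f$, where $W$ is the weight associated with $f$.
\end{proposition}

\begin{proof}
Set $\mathcal Tf=g_W+\cH f$. By Propositions~\ref{hankel} and~\ref{selfdual} and Lemma~\ref{Wok}, one has $\mathcal Tf\ll q^{-1/(3d)}E$, uniformly in $f\in\cB$. Hence $\mathcal T(\cB)\subset\cB$ when $q$ is large. By the Schauder--Tychonoff theorem, it is enough to check that $\mathcal T$ is continuous.

Let $f_m\to f$ in $\cB$. By Proposition~\ref{quad}(3) and the bound $|f_m|\le E$, the integrals $\int\varphi\,d\alpha_j$ associated with $f_m$ converge to that associated with $f$, whenever $\varphi$ is continuous and $\varphi E$ is integrable on $I_j$. This has two consequences.

First, $\cH_jf_m\to\cH_jf$ pointwise. The domination in Proposition~\ref{hankel} then gives $\cH f_m\to\cH f$ pointwise.

Second, by \eqref{tail}, the defects of the $f_m$ converge pointwise to that of $f$. Being holomorphic and locally uniformly bounded, they converge locally uniformly, and so do the corresponding functions $M$ and $W_1$. By \eqref{gK} each $g_T$ converges pointwise, and by \eqref{gT} so does $g_W$.

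Thus $\mathcal Tf_m\to\mathcal Tf$ pointwise and boundedly, hence in $\cB$.
\end{proof}

From now on, $f$ is such a fixed point, $(a_n)$ is its associated sequence, $F(s)=\sum a_nn^{-s}$ and $G=G_W$. Take Mellin transforms in $f=g_W+\cH f$. By Propositions~\ref{hankel} and~\ref{selfdual} and by \eqref{BF}, for $1<\sigma<3$,
\begin{equation}\label{decomp}
F(s)=G(s)+R(s),\qquad\text{where } R(s)=B(s)+X(s)B(1-s).
\end{equation}
The right-hand side is holomorphic for $-2<\sigma<3$, with polynomial growth on closed substrips. It continues $F$ to this strip, where $F(s)=X(s)F(1-s)$. Since $X$ is holomorphic for $\sigma<9/2$, this relation extends $F$ to an entire function, which has finite order by Stirling's formula.

Finally, $|a_n|\le1$ and $\log F(s)=\sum_p\sum_{m\ge1}m^{-1}a_p^m\,p^{-ms}$, so (S$_1$) and (S$_4$) hold. This proves Theorem~\ref{main}(1). Note also that $\sum_p|a_p|/p<\infty$, whence
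\begin{equation}\label{right}
|F(s)|\asymp1\qquad(\sigma\ge1).
\end{equation}
In particular, all non-real zeros of $F$ satisfy $0<\beta<1$.

\section{The zeros of $F$}\label{seczeros}

Items (2) and (3) of Theorem~\ref{main} are obtained by comparing the two terms of \eqref{decomp}. This is done at every height in Section~\ref{secfree}, and at typical heights in Section~\ref{secdist}. Both arguments use the bound
\begin{equation}\label{sizeR}
R(\sigma+iv)\ll\tau(t)^{\frac94(b_--\sigma)_+}M(t)\qquad\big(\tfrac12\le\sigma\le1,\ |v-t|\le1\big).
\end{equation}
For the term $B(\sigma+iv)$, this is the definition of $M$. For the other term, \eqref{defM} gives $|B(1-\sigma-iv)|\le\tau^{\frac94(b_--1+\sigma)}M(t)$, while $X(\sigma+iv)\ll D(t)^{1-2\sigma}\le\tau^{\frac94(1-2\sigma)}$.

\subsection{The zero-free strip. Proof of Theorem~\ref{main}(2)}\label{secfree}

Let $s=\sigma+it$ with $1/2\le\sigma\le b_--\ep$. By \eqref{sizeR}, with the roles of $t$ and $v$ exchanged, and by \eqref{Wlow}, every $v\in[t-1,t+1]$ satisfies
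$$
W(v)\gg D(t)^{\,b_--1/2}\,\tau^{-2\ep-\frac94(b_--\sigma)}\,|R(s)|.
$$
Insert this in \eqref{sizeG}. Since $D(t)\ge q^{1/2}\tau^{9/2}$ and $b_--\sigma\ge\ep$, one gets
$$
|G(s)|\gg D(t)^{\,b_--\sigma}\,\tau^{-2\ep-\frac94(b_--\sigma)}\,|R(s)|\ge q^{\ep/2}\,|R(s)|.
$$
The implied constant does not depend on $q$, and $G(s)\neq0$ by \eqref{sizeG}. So when $q$ is large, $|R(s)|<|G(s)|$, and $F(s)\ne0$. The functional equation covers the range $1-b_-+\ep\le\sigma\le1/2$. \qed

\subsection{The horizontal distribution. Proof of Theorem~\ref{main}(3)}\label{secdist}

Now $q$ is fixed, the constants may depend on it, and $T$ is a large real number.

\begin{lemma}\label{typical}
There are sets $\mathcal G_T\subset[T,2T]$ of measure $T-o(T)$ such that, uniformly for $t\in\mathcal G_T$, $|v-t|\le1$ and $1/2\le\sigma\le1$,
$$
|G(\sigma+iv)|=T^{\frac d2(b(t)-\sigma)+o(1)},\qquad|R(\sigma+iv)|\le T^{\frac94(b_--\sigma)_++o(1)}.
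$$
\end{lemma}

\begin{proof}
Three sets of measure $o(T)$ are removed from $[T,2T]$. Recall that $\omega\le1$.

For each fixed $\eta$, Proposition~\ref{large} shows that $M(t)\le2\tau^\eta$ outside a set of measure $O_\eta(T^{1-\eta/2})$. Letting $\eta$ tend to $0$ slowly enough, one has $M(t)\le T^{o(1)}$ outside a set of measure $o(T)$. With \eqref{sizeR}, this gives the bound for $R$.

The variation of $b$ on $[T/2,3T]$ is $O(\log T)$. So the integral over $t\in[T,2T]$ of the oscillation of $b$ on $[t-\sqrt T,t+\sqrt T]$ is $O(\sqrt T\log T)$. Outside a set of measure $o(T)$ this oscillation is at most $1/\log T$, and then
$$
\int_\R e^{-|t-u|/10}W_0(u)\,du=T^{\frac d2(b(t)-\frac12)+o(1)}.
$$

Finally, by \eqref{W1},
$$
\int_T^{2T}\!\!\int_\R e^{-|t-u|/10}W_1(u)\,du\,dt\ll T^{\frac d2(b_--\frac12)+1-\ep/2}.
$$
Hence the inner integral is at most $T^{\frac d2(b_--\frac12)}$ outside a set of measure $o(T)$. As $b(t)\ge b_-$, the estimate for $G$ follows from \eqref{sizeG}.
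\end{proof}

Let $\Omega=\{s:-1<\sigma<2,\ |\Im s|<1\}$. For $b\in[b_-,b_+]$, set
$$
U_b(s)=\tfrac d2\big((b-\sigma)_++(1-b-\sigma)_+\big).
$$

\begin{lemma}\label{potential}
As $T\to\infty$, the function $s\mapsto\dfrac{\log|F(s+it)|}{\log T}-U_{b(t)}(s)$ tends to $0$ in $L^1_{\rm loc}(\Omega)$, uniformly in $t\in\mathcal G_T$.
\end{lemma}

\begin{proof}
Let $T_m\to\infty$ and $t_m\in\mathcal G_{T_m}$ be such that $b(t_m)$ tends to some $b$. It is enough to show that a subsequence of $u_m(s)=\log|F(s+it_m)|/\log T_m$ converges to $U_b$.

The $u_m$ are subharmonic and uniformly bounded from above on $\Omega$. By \eqref{right}, they tend to $0$ where $\sigma\ge1$. On a domain, a sequence of subharmonic functions which is bounded from above, and which does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function \cite[Theorem 4.1.9]{Hormander}. So one may assume that $u_m\to u$ in $L^1_{\rm loc}(\Omega)$ and almost everywhere, with $u$ subharmonic. The limit is identified in three regions.

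\begin{itemize}
\item If $1/2<\sigma<b$, then $\frac94(b_--\sigma)_+<\frac d2(b-\sigma)$. By Lemma~\ref{typical}, $G$ dominates $R$, so $u=\frac d2(b-\sigma)=U_b$ almost everywhere in this region.
\item If $\sigma>b$, Lemma~\ref{typical} and \eqref{right} give $u\le0$ almost everywhere, hence everywhere by subharmonicity. Since $u=0$ almost everywhere for $\sigma>1$, the maximum principle yields $u=0=U_b$ on $\Omega\cap\{\sigma>b\}$.
\item The functional equation gives $u(s)=d(\frac12-\sigma)+u(1-\bar s)$ almost everywhere. The function $U_b$ satisfies the same relation, so $u=U_b$ almost everywhere for $\sigma<1/2$ as well.\qedhere
\end{itemize}
\end{proof}

The zeros can now be counted. Let $\varphi\in C_c^\infty(-1,2)$, and let $\chi\in C_c^\infty(-1,1)$ have integral $1$. In the sense of distributions,
$$
\Delta\log|F|=2\pi\sum_\rho\delta_\rho,\qquad\Delta U_b=\tfrac d2(\delta_b+\delta_{1-b})\otimes dt.
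$$
Test Lemma~\ref{potential} against the Laplacian of $\varphi\otimes\chi$. Uniformly in $t\in\mathcal G_T$,
$$
\sum_\rho\varphi(\beta)\chi(\gamma-t)=\frac d{4\pi}\Big(\varphi(b(t))+\varphi(1-b(t))+o(1)\Big)\log T.
$$
By \eqref{rvm}, an interval of length $2$ at height $\asymp T$ contains $O(\log T)$ ordinates $\gamma$. This controls the set $[T,2T]\setminus\mathcal G_T$ and the two endpoints, so an integration over $[T,2T]$ gives
\begin{equation}\label{count}
\sum_{T<\gamma\le2T}\varphi(\beta)=\frac{d\log T}{2\pi}\int_T^{2T}h(\log^2\tau)\,dt+o(T\log T),
\end{equation}
where $h$ is the $1$-periodic function equal to $\frac12\big(\varphi(b_0)+\varphi(1-b_0)\big)$ on $[0,1)$.

By the choice of $b_0$ and the symmetry of $\nu$, the mean of $h$ is $\int\varphi\,d\nu$. Under the change of variable $\xi=\log^2\tau$, the measure $dt$ has a monotone density, of size $O(T/\log T)$. An integration by parts then shows that
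$$
\int_T^{2T}h(\log^2\tau)\,dt=T\int\varphi\,d\nu+O(T/\log T).
$$
Summing \eqref{count} over dyadic ranges, one concludes that
$$
\sum_{0<\gamma\le T}\varphi(\beta)=\Big(\int\varphi\,d\nu+o(1)\Big)\frac d{2\pi}\,T\log T.
$$
In view of \eqref{rvm}, the horizontal distribution of $F$ is $\nu$. This ends the proof of Theorem~\ref{main}. \qed

\end{document}
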